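\documentclass[12pt,fleqn,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\sect}[1]{\bigskip\stepcounter{section}{\bf\thesection. #1}.}

\begin{document}
\title{\bf Generalized Orthogonality and Ruzsa's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ruzsa conjectured in 1971 that a sequence of integers which preserves
congruences and satisfies $\limsup|a_n|^{1/n}<e$ is a polynomial in $n$.
We prove this conjecture, using prime moduli only. The sequence is treated
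as a linear functional on rational functions with prescribed poles. An
orthogonality relation leads to a recurrence for the moments of this
functional, and the recurrence is shown to have no nontrivial solution
that is minimal modulo many primes. We also find the exact growth
threshold for sets of primes of positive density and for congruences of
higher order.
\end{abstract}

\bigskip
{\bf Running title}: Ruzsa's conjecture

\bigskip
{\em 2020 Mathematics Subject Classification}: Primary 11B50, 11B37.
Secondary 12H25, 41A20.

{\em Key words and phrases}. Pseudo-polynomials, Ruzsa's conjecture, moment
functionals, multipoint interpolation, minimal solutions, $G$-functions.

\vfill\eject

\sect{Introduction}
The values $a_0,a_1,\dots$ of a polynomial with integer coefficients satisfy
\begin{equation}\label{cong}
a_{n+m}\equiv a_n \pmod m,\qquad n\ge0,\ m\ge1 .
\end{equation}
Integer sequences with this property are called pseudo-polynomials. Hall
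\cite{Ha} and Ruzsa \cite{Ru} showed in 1971 that a pseudo-polynomial with
$\limsup|a_n|^{1/n}<e-1$ is a polynomial in $n$, with rational coefficients.
There are other pseudo-polynomials for which $|a_n|^{1/n}\to e$, and Ruzsa
conjectured that $e$ is the true threshold, that is, that (\ref{cong}) and
\begin{equation}\label{growth}
\limsup_{n\to\infty}|a_n|^{1/n}<e
\end{equation}
force $a_n$ to be a polynomial. Perelli and Zannier \cite{Pe:Za} proved that
under (\ref{growth}) the series $\sum a_nx^n$ satisfies a linear differential
equation, and they replaced $e-1$ by $e^{0.66}$. Zannier \cite{Za} brought in
the theory of $G$-functions and reached $e^{0.75}=2.117\ldots$, which is the
best bound known to us. More recently the conjecture was confirmed by
Delaygue and Rivoal \cite{De:Ri} when the series is algebraic, and by Delaygue
\cite{De} when it has at most two singular directions.

In this paper we prove the conjecture. Our formulation has a parallel in the work
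of Ismail and Masson \cite{Is:Ma} on $R$-fractions. They attach to a
multipoint interpolation problem a linear functional on rational functions
with poles at the nodes. They pass between orthogonality relations for the
functional and recurrence relations, and they identify the functional through
the minimal solution of the recurrence. We work with the nodes
$0,1,2,\dots$, with several functionals in place of one, and with minimality
measured $p$-adically. The recurrences are then of arbitrary order.

In Section 2 we introduce the functionals. Their moments against the rational
functions
\begin{equation}\label{Rn}
R_n(x):=\frac{n!}{x(x-1)\cdots(x-n)}=\sum_{j=0}^n\binom nj\frac{(-1)^{n-j}}{x-j}
\end{equation}
are the finite differences of $\{a_n\}$. We show that an orthogonality
relation which is imposed at sufficiently many nodes persists at all of them.
This gives the differential equation. In the setting of (\ref{cong}) the result
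is that of Perelli and Zannier, and the pigeonhole argument is theirs.

Section 3 contains the new step. The moments $b_n$ satisfy a recurrence with
polynomial coefficients, and (\ref{cong}) says that $b_n$ vanishes modulo $p$
from $n=p$ onward. Thus $\{b_n\}$ behaves as a minimal solution at every prime,
and one would like to recover it by running the recurrence backward. The
obstacle is that the backward recurrence divides by $p$ at certain steps. We
overcome it by taking $p$ steps at a time and finding a lattice which the
resulting transfer matrix preserves. For infinitely many $p$ this expresses a
given moment as a $p$-integral combination of moments beyond the $p$th, so the
moment is zero. The lattice is built by saturation, as in the regularity
criterion of G\'erard and Levelt \cite{Ge:Le}. The use of blocks of length $p$
was suggested by the Frobenius antecedents of Christol and Dwork \cite{Ch:Dw}.
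The only deep result that we quote is the theorem of Andr\'e, Chudnovsky and
Katz on $G$-operators.

In Section 4 we combine the two steps and give three examples. The first two
determine the exact threshold when the moduli are restricted to a set of
primes, and when the congruences are of higher order. The third shows that a
growth condition cannot be dispensed with in Section 3.

We write $E$ for the shift $Ea_n=a_{n+1}$, we put $\Delta:=E-1$, and we set
\begin{equation}\label{bn}
b_n:=\Delta^na_0,\qquad\text{so that}\qquad a_n=\sum_{k=0}^n\binom nk b_k .
\end{equation}
Thus $a_n$ is a polynomial in $n$ if and only if $b_n=0$ for all large $n$.
The letter $p$ denotes a prime, $v_p$ is the $p$-adic valuation, and
$\Z_{(p)}$ is the ring of rationals with $v_p\ge0$. The valuation of a matrix
is the least valuation of its entries. The lower density of a set $\cP$ of
primes is
\[
\dens\cP:=\liminf_{x\to\infty}\frac{\vartheta_\cP(x)}{x},\qquad
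\vartheta_\cP(x):=\sum_{p\in\cP,\ p\le x}\log p .
\]
A series $\sum u_ny^n\in\Q[[y]]$ is a $G$-function if it satisfies a nonzero
linear differential equation over $\Q(y)$ and if, for some $C$, both $|u_n|$
and the least common denominator of $u_0,\dots,u_n$ are at most $C^{n+1}$.

\sect{Generalized Orthogonality}
Let $\{a_n\}$ be a sequence of integers. On the space of rational functions
whose poles are simple and lie in $\{0,1,2,\dots\}$ we define linear
functionals
\[
\cL_i[F]:=\sum_{j\ge0}a_{i+j}\operatorname*{Res}_{x=j}F(x),\qquad i\ge0 .
\]
By (\ref{Rn}), for every polynomial $Q$,
\begin{equation}\label{LQ}
\cL_i[Q\,R_n]=\sum_{j=0}^n(-1)^{n-j}\binom nj Q(j)\,a_{i+j} .
\end{equation}
In particular $\cL_0[R_n]=b_n$. The congruences will enter through a sequence
of positive integers $D_n$ such that
\begin{equation}\label{Dn}
D_n\mid D_{n+1},\qquad D_n\mid b_n\quad(n\ge0),\qquad
\liminf_{n\to\infty}\frac{\log D_n}{n}\ge\delta>0 .
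\end{equation}
A theorem of Favard type produces a functional from a recurrence. We need a
result in the opposite direction.

\begin{thm}\label{orth}
Assume (\ref{Dn}) and $\limsup|a_n|^{1/n}<e^\delta$. Then there are polynomials
$Q_0,\dots,Q_{\nu-1}\in\Q[x]$, not all zero, for which the orthogonality relation
\begin{equation}\label{orthrel}
\sum_{i=0}^{\nu-1}\cL_i[Q_i\,R_n]=0,\qquad n\ge0,
\end{equation}
holds. Equivalently, $\sum_iQ_i(n)\,a_{n+i}=0$ for all $n\ge0$.
\end{thm}

\pf Put $w_n:=\sum_iQ_i(n)a_{n+i}$. By (\ref{LQ}) the left side of
(\ref{orthrel}) is $\Delta^nw_0$, which proves the equivalence.

Choose $1<\rho<\tau<e^\delta$ and $C\ge1$ with $|a_n|\le C\rho^n$ for all $n$.
Then $D_n\ge\tau^n$ for large $n$. Fix an integer $h\ge2$ so large that
$\kappa:=(eh)^{1/h}$ satisfies
\begin{equation}\label{hchoice}
(\kappa\rho)^{1+1/h}<\tau^{1-1/h} .
\end{equation}
Let $\nu:=h(h+1)$, let $d$ be a large integer, and put $N:=hd$. We look for
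\[
Q_i(x)=\sum_{l=0}^{d-1}c_{i,l}\binom xl,\qquad c_{i,l}\in\Z .
\]
For $l<d$ and $n\ge N$ we have
$\binom nl\le h^l(1+1/h)^n\le\kappa^n$. Hence, for every $n\ge0$, $w_n$ is a
linear form in the $(h+1)N$ unknowns $c_{i,l}$ whose coefficients are integers
of modulus at most $C\rho^\nu(\kappa\rho)^{\max(n,N)}$. By Siegel's lemma the
$N$ equations $w_0=\dots=w_{N-1}=0$ have a nonzero integer solution with
\[
|c_{i,l}|\le\bigl((h+1)N\,C\rho^\nu(\kappa\rho)^N\bigr)^{1/h} .
\]
For this solution
\begin{equation}\label{upper}
|w_n|\le C'n^2(\kappa\rho)^{(1+1/h)n},\qquad n\ge N,
\end{equation}
where $C'$ depends on neither $d$ nor $n$.

Suppose that some $w_n$ is nonzero, and take the least such $n$. Then $n\ge N$
and $w_n=\Delta^nw_0=\sum_i\cL_i[Q_iR_n]$. By the lemma below this integer is
divisible by $D_{n-d}$. Since $n-d\ge d$ and $d\le n/h$, we get
$|w_n|\ge\tau^{(1-1/h)n}$ when $d$ is large. This contradicts (\ref{hchoice})
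and (\ref{upper}) for large $d$. Therefore all the $w_n$ vanish. \done

\begin{lem}
Assume (\ref{Dn}). For $i\ge0$ and $0\le l\le n$ the number
$\cL_i[\binom xlR_n(x)]$ is an integer divisible by $D_{n-l}$.
\end{lem}

\pf The product in (\ref{Rn}) gives the contiguous relations
\[
R_k(x-1)=R_k(x)+R_{k+1}(x),\qquad
\binom xlR_n(x)=\binom nlR_{n-l}(x-l).
\]
Also $\cL_i[F(x-1)]=\cL_{i+1}[F(x)]$. The first relation therefore yields
$\cL_{i+1}[R_k]=\cL_i[R_k]+\cL_i[R_{k+1}]$, and induction on $i$ shows that
$D_k$ divides $\cL_i[R_k]$ for all $i$ and $k$. By the second relation the
number in question is $\binom nl\cL_{i+l}[R_{n-l}]$. \done

\begin{cor}\label{Gfun}
Let $\{a_n\}$ be a sequence of integers with $\limsup|a_n|^{1/n}<\infty$ which
satisfies a nontrivial linear recurrence with coefficients in $\Q[n]$. Then
$g(y):=\sum b_ny^n$ is a $G$-function. This applies in particular under the
hypotheses of Theorem \ref{orth}.
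\end{cor}

\pf The recurrence gives a linear differential equation over $\Q(x)$ for
$f(x)=\sum a_nx^n$, and hence one for $g(y)=(1+y)^{-1}f(y/(1+y))$. The $b_n$
are integers, and $|a_n|\le C\rho^n$ implies $|b_n|\le C(1+\rho)^n$. \done

\sect{Minimal Solutions Modulo $p$}
We shall use the following known facts about $G$-operators, which are the
differential operators that satisfy Galochkin's condition. They are due to
the Chudnovskys \cite{Ch:Ch}, Katz \cite{Ka}, Bombieri and Andr\'e. See
\cite[\S3]{An2} for a summary and \cite{An1}, \cite{Dw:Ge:Su} for proofs.
\begin{itemize}
\item[(G1)] A nonzero operator of least order that annihilates a nonzero
$G$-function is a $G$-operator. In particular $d/dy$ is one.
\item[(G2)] A $G$-operator is Fuchsian, and its exponents at every point,
including $\infty$, are rational.
\item[(G3)] A product of $G$-operators is a $G$-operator.
\item[(G4)] Every solution in $\Q[[y]]$ of a $G$-operator is a $G$-function.
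\end{itemize}

\begin{thm}\label{minimal}
Let $g(y)=\sum b_ny^n\in\Q[[y]]$ be a $G$-function. Suppose that there are a
positive integer $K$ and a set of primes $\cP$ with $\dens\cP>0$ such that
\begin{equation}\label{vanish}
v_p(b_n)\ge1\qquad\text{whenever } p\in\cP \text{ and } Kp\le n\le p^{3/2}.
\end{equation}
Then $g$ is a polynomial.
\end{thm}

\pf We may assume $g\ne0$. Let $L$ be an operator of least order $r$ that
annihilates $g$. It can be chosen over $\Q(y)$, and after multiplication on the
left by a rational function it has the form
\[
L=\sum_{j=0}^sy^jS_j\Bigl(y\frac d{dy}\Bigr),\qquad S_j\in\Z[x],\quad S_0S_s\ne0 .
\]
The indicial polynomials at $0$ and $\infty$ are $S_0(x)$ and $S_s(-x)$. By (G1)
and (G2) both have degree $r$ and only rational roots. Put
$P_i(x):=S_{s-i}(x+i)$. The coefficient of $y^{n+s}$ in $Lg=0$ gives
\begin{equation}\label{rec}
P_0(n)b_n+P_1(n)b_{n+1}+\dots+P_s(n)b_{n+s}=0,\qquad n\ge0 .
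\end{equation}
Here $P_0$ and $P_s$ have degree $r$ and only rational roots. If $s=0$ we are
done, so let $s\ge1$. Fix an integer $c\ge0$ which exceeds all the roots of
$P_0P_s$. It suffices to prove that $b_c=0$.

Write (\ref{rec}) as $V_{n+1}=A(n)V_n$, $n\ge c$, where $V_n$ is the column
$(b_n,\dots,b_{n+s-1})^{\rm T}$ and $A(x)$ is the companion matrix. The matrices
$P_sA$ and $P_0A^{-1}$ have entries in $\Z[x]$, and $\det A=\pm P_0/P_s$. Let
\[
U_c:=I,\qquad U_n:=A(n-1)\cdots A(c),\qquad
e_p(N):=\max_{c\le n\le N}\bigl(-v_p(U_n)\bigr)\ge0 .
\]
If $\{u_n\}_{n\ge c}$ is any rational solution of (\ref{rec}), then $L$ maps
$\sum_{n\ge c}u_ny^n$ to a polynomial of degree less than $c+s$. This series is
therefore annihilated by $(d/dy)^{c+s}L$, and it is a $G$-function by (G3) and
(G4). (An argument of this kind occurs in \cite{Fi:Ri}.) The columns of $U_n$
come from $s$ such solutions. Consequently there is a constant $C_0$ with
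\begin{equation}\label{size}
\sum_pe_p(N)\log p\le C_0(N+1),\qquad N\ge c .
\end{equation}

From now on $p$ is large in terms of $L$, $c$ and $K$. In particular the
leading coefficients of $P_0$ and $P_s$ and the denominators of their roots are
prime to $p$. For every root $\alpha$ of $P_0P_s$ we also have
\begin{equation}\label{simple}
0\le v_p(n-\alpha)\le1,\qquad c\le n\le p^{3/2},
\end{equation}
because $n-\alpha$ is a positive rational whose numerator is less than $p^2$.

Let $t$ be an indeterminate, and let $v$ be the Gauss valuation on $\Q(t)$,
so that $v(\sum c_kt^k)=\min v_p(c_k)$. Its valuation ring $\cO$ is a discrete
valuation ring with uniformizer $p$. The substitution $\sigma:t\mapsto t+1$
preserves $v$. The transfer matrix over $j$ blocks of length $p$ is
\[
T_j(t):=A(c+pt+pj-1)\cdots A(c+pt+1)\,A(c+pt),\qquad T_0:=I .
\]
It satisfies $T_{i+j}(t)=T_i(t+j)\,T_j(t)$ and, for integers $m\ge0$,
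\begin{equation}\label{TU}
T_j(m)=U_{c+p(m+j)}\,U_{c+pm}^{-1},\qquad T_j(m)V_{c+pm}=V_{c+p(m+j)} .
\end{equation}
Moreover
\begin{equation}\label{NW}
T_j(t)=\frac{N_j(pt)}{W_j(pt)},\qquad W_j(z):=\prod_{n=c}^{c+pj-1}P_s(n+z),
\end{equation}
where the matrix $N_j(z)$ has entries in $\Z[z]$. For a root $\alpha$ of
$P_0P_s$, the valuation $v(n-\alpha+pt)$ is $1$ if $n\equiv\alpha\pmod p$ and is
$0$ otherwise. Each block contains exactly one such $n$, and $P_0$ and $P_s$
both have degree $r$. Hence
\begin{equation}\label{unimod}
v\bigl(W_j(pt)\bigr)=rj,\qquad v\bigl(\det T_j(t)\bigr)=0 .
\end{equation}

Let $\Lambda_j$ be the $\cO$-module of row vectors generated by all the rows of
$T_0,T_1,\dots,T_j$. It is free of rank $s$, and
\[
\cO^s=\Lambda_0\subseteq\Lambda_1\subseteq\Lambda_2\subseteq\cdots\subset\Q(t)^s .
\]
Call $p$ {\em stable} if $\Lambda_j=\Lambda_{j+1}$ for some $j\le p^{1/3}$.
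By Lemma \ref{many} below, $\cP$ contains infinitely many stable primes. By
Lemma \ref{back} and (\ref{vanish}), $v_p(b_c)\ge1$ for all of them that are
large enough. Thus $b_c=0$. \done

We keep this notation in the next three lemmas. The first allows us to pass
from the generic point $t$ to an integer point.

\begin{lem}\label{point}
Let $F\in\Z[z]$ be nonzero and suppose that $\mu:=v(F(pt))<p$. Then among any
$\mu+1$ consecutive integers there is an $m$ with $v_p(F(pm))=\mu$.
\end{lem}

\pf The coefficient of $t^k$ in $F(pt)$ is divisible by $p^k$. So the reduction
of $p^{-\mu}F(pt)$ modulo $p$ is a nonzero polynomial of degree at most $\mu$.
It cannot vanish at $\mu+1$ distinct residues. \done

\begin{lem}\label{many}
The set $\cP$ contains infinitely many stable primes.
\end{lem}

\pf Let $p$ be a large prime which is not stable, and let $J$ be an integer with
$1\le J\le p^{1/3}$. We claim that
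\begin{equation}\label{lower}
e_p\bigl(c+(r+1)pJ\bigr)\ge J/s^2 .
\end{equation}
The inclusions $\Lambda_0\subset\dots\subset\Lambda_J$ are strict, so
$\Lambda_J/\Lambda_0$ has length at least $J$. The module $p^{-k}\cO^s/\cO^s$
has length $ks$. Hence, for some $j\le J$, an entry of $T_j(t)$ has valuation
at most $-J/s$. By (\ref{NW}) and (\ref{unimod}) this entry is $F(pt)/W_j(pt)$,
where $F\in\Z[z]$ and
\[
\mu:=v(F(pt))\le rj-J/s\le rJ<p .
\]
By Lemma \ref{point} there is an integer $m$ with $0\le m\le rJ$ and
$v_p(F(pm))=\mu$. Since $v_p(W_j(pm))\ge rj$, we obtain
\begin{equation}\label{big}
v_p\bigl(T_j(m)\bigr)\le-J/s .
\end{equation}
Next,
\[
\det U_{c+pm}=\pm\prod_{n=c}^{c+pm-1}\frac{P_0(n)}{P_s(n)} .
\]
By (\ref{simple}) the products of the $P_0(n)$ and of the $P_s(n)$ both have
valuation $rm$. So this determinant is a $p$-adic unit. Write $e_p$ for the left
side of (\ref{lower}). Cramer's rule gives
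$v_p(U_{c+pm}^{-1})\ge-(s-1)e_p$, and then (\ref{TU}) gives
$v_p(T_j(m))\ge-se_p$. Comparison with (\ref{big}) proves (\ref{lower}).

Now suppose that only finitely many primes in $\cP$ are stable. Let $X$ be a
large integer. For $p\in\cP$ with $X^{3/4}<p\le X$, take $J=\lfloor X/p\rfloor$.
Then $X/(2p)\le J\le X^{1/4}\le p^{1/3}$. The function $e_p(N)$ is nondecreasing,
so (\ref{lower}) and (\ref{size}) yield
\[
\frac{X}{2s^2}\sum_{p\in\cP,\ X^{3/4}<p\le X}\frac{\log p}{p}
\le C_0\bigl(c+(r+1)X+1\bigr).
\]
Thus the sum on the left is bounded as $X\to\infty$. But by partial summation
it equals
\[
\int_{X^{3/4}}^X\frac{\vartheta_\cP(u)}{u^2}\,du+O(1)
\ge\Bigl(\frac{\dens\cP}{4}+o(1)\Bigr)\log X .
\]
This contradiction proves the lemma. \done

\begin{lem}\label{back}
If $p$ is a large stable prime, then $b_c$ is a linear combination, with
coefficients in $\Z_{(p)}$, of the $b_n$ with $Kp\le n\le p^{3/2}$.
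\end{lem}

\pf Let $\Lambda:=\Lambda_j=\Lambda_{j+1}$, where $j\le p^{1/3}$. Since
$T_{i+1}(t)=T_i(t+1)T_1(t)$, we have
$(\sigma\Lambda)T_1\subseteq\Lambda_{j+1}=\Lambda$. Now $\sigma$ preserves $v$,
and $v(\det T_1)=0$ by (\ref{unimod}). So the determinant of a basis of
$(\sigma\Lambda)T_1$ has the same valuation as the determinant of a basis of
$\Lambda$, and the inclusion is an equality. Iterating it we find
\begin{equation}\label{invariant}
\Lambda=(\sigma^k\Lambda)\,T_k(t),\qquad k\ge0 .
\end{equation}

The ring $\cO$ is local, so a basis of $\Lambda$ can be selected from its
generators. Let $B(t)$ be the matrix of such a basis. Its $l$th row is a row of
$T_{j_l}(t)$ for some $j_l\le j$. By (\ref{NW}),
\[
B(t)=W(pt)^{-1}M(pt),\qquad W:=\operatorname{diag}(W_{j_1},\dots,W_{j_s}),
\]
where $M(z)$ has entries in $\Z[z]$. Put $F:=\det M$. From
$\Lambda\supseteq\cO^s$ we get $v(\det B)\le0$, and so
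$\mu:=v(F(pt))\le rsj<p$. By Lemma \ref{point} we can choose an integer $k$ with
\begin{equation}\label{kchoice}
K\le k\le K+rsj,\qquad v_p(F(pk))=\mu .
\end{equation}
Since $j\le p^{1/3}$ and $p$ is large, we have
\begin{equation}\label{range}
c+p(k+j)+s\le p^{3/2} .
\end{equation}

The row $\varepsilon:=(1,0,\dots,0)$ belongs to $\Lambda$. By (\ref{invariant})
there is a row $\xi(t)\in\cO^s$ such that
\begin{equation}\label{repr}
\varepsilon=\xi(t)\,B(t+k)\,T_k(t).
\end{equation}
We show that $\xi$ is regular at $t=0$ and that $\xi(0)\in\Z_{(p)}^s$. Solving
(\ref{repr}) for $\xi$ gives
\[
\xi(t)=\varepsilon\,T_k(t)^{-1}\,
\frac{\operatorname{adj}M(pt+pk)\;W(pt+pk)}{F(pt+pk)} .
\]
A common denominator for its entries is therefore
\[
F(pt+pk)\prod_{n=c}^{c+pk-1}P_0(n+pt).
\]
Let $\mathcal S$ be the multiplicative set of polynomials in $\Z_{(p)}[t]$ whose
constant term is a unit. By (\ref{kchoice}), $p^{-\mu}F(pt+pk)\in\mathcal S$.
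Each linear factor of $P_0(n+pt)$ can be written as
\[
n-\alpha+pt=(n-\alpha)\Bigl(1+\frac{p}{n-\alpha}\,t\Bigr),
\]
and the last factor lies in $\mathcal S$ by (\ref{simple}) and (\ref{range}).
So every entry of $\xi$ has the form $G/S$ with $G\in\Q[t]$ and
$S\in\mathcal S$. As $v(S)=0$ and $v(G/S)\ge0$, the coefficients of $G$ lie in
$\Z_{(p)}$. Hence $G(0)/S(0)\in\Z_{(p)}$, as claimed.

The matrices $B(t+k)$ and $T_k(t)$ are also regular at $t=0$, because
$P_s(n)\ne0$ for $n\ge c$. We put $t=0$ in (\ref{repr}) and multiply on the right
by $V_c$. By (\ref{TU}) the result is
\[
b_c=\xi(0)\,B(k)\,V_{c+pk} .
\]
Again by (\ref{TU}), the $l$th entry of $B(k)V_{c+pk}$ is an entry of
$V_{c+p(k+j_l)}$. By (\ref{kchoice}) and (\ref{range}) it is one of the $b_n$
with $Kp\le n\le p^{3/2}$. \done

\noindent{\bf Remark.} No bound on the order of $L$ or on the number of its
singularities was needed. The rate of exponential growth of $\{a_n\}$ therefore
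matters only in Theorem \ref{orth}. This is why the threshold of that theorem
can be reached.

\sect{Congruence Preserving Sequences}
We now combine Sections 2 and 3. As before, $\{a_n\}$ is a sequence of integers
and $b_n$ is given by (\ref{bn}).

\begin{thm}\label{main}
Assume (\ref{Dn}), and assume that for some positive integer $K$ the primes $p$
with $p\mid D_{Kp}$ have positive lower density. If
\begin{equation}\label{thr}
\limsup_{n\to\infty}|a_n|^{1/n}<e^\delta,
\end{equation}
then $a_n$ is a polynomial in $n$. If $n^{-1}\log D_n\to\delta$, the conclusion
fails when equality is allowed in (\ref{thr}).
\end{thm}

\pf By Corollary \ref{Gfun} the series $\sum b_ny^n$ is a $G$-function. If
$p\mid D_{Kp}$, then $p\mid b_n$ for all $n\ge Kp$. Theorem \ref{minimal} now
shows that $b_n=0$ for large $n$.

The last assertion is the classical construction of \cite{Ha}, \cite{Ru}. In
(\ref{bn}) the coefficient of $b_n$ in $a_n$ is $1$. We can therefore choose
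$b_n\in D_n\Z$ successively so that $D_n\le a_n<2D_n$. Then
$a_n^{1/n}\to e^\delta>1$, and $a_n$ is not a polynomial. \done

To apply the theorem we translate congruences into divisibility of the moments.

\begin{lem}\label{transl}
For a prime $p$ and an integer $k\ge1$ the conditions
\begin{equation}\label{higher}
(E^p-1)^ia_n\equiv0\pmod{p^i},\qquad n\ge0,\quad1\le i\le k,
\end{equation}
hold if and only if $p^i\mid b_n$ whenever $1\le i\le k$ and $n\ge ip$.
\end{lem}

\pf Since $E=1+\Delta$, the second set of conditions says that
$\Delta^{ip}a_n\equiv0\pmod{p^i}$ for all $n\ge0$ and $1\le i\le k$. We have
$\Delta^p=(E^p-1)+pH$ with $H\in\Z[E]$. The binomial expansions of
$\bigl((E^p-1)+pH\bigr)^i$ and $(\Delta^p-pH)^i$ give the two implications. \done

\begin{cor}[Ruzsa's conjecture]\label{ruzsa}
Suppose that $a_{n+p}\equiv a_n\pmod p$ for all $n\ge0$ and all primes $p$, and
that $\limsup|a_n|^{1/n}<e$. Then $a_n$ is a polynomial in $n$.
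\end{cor}

\pf By Lemma \ref{transl} with $k=1$, the number $D_n:=\prod_{p\le n}p$ divides
$b_n$. The prime number theorem gives (\ref{Dn}) with $\delta=1$, and Theorem
\ref{main} applies with $K=1$. \done

When a recurrence is known in advance, any exponential bound is enough. This
extends the result of \cite{De:Ri} from algebraic series to $G$-functions.

\begin{cor}\label{holo}
Suppose that $\{a_n\}$ satisfies a nontrivial linear recurrence with coefficients
in $\Q[n]$ and that $\limsup|a_n|^{1/n}<\infty$. If $a_{n+p}\equiv a_n\pmod p$
for all $n\ge0$ and all $p$ in a set of positive lower density, then $a_n$ is a
polynomial in $n$.
\end{cor}

\pf Combine Corollary \ref{Gfun}, Lemma \ref{transl} and Theorem \ref{minimal}.
\done

\bigskip

{\bf Example 4.1: Sets of Primes}.
Let $\cP$ satisfy $\vartheta_\cP(x)\sim\delta x$ with $\delta>0$, and assume
$a_{n+p}\equiv a_n\pmod p$ only for $p\in\cP$. By Lemma \ref{transl} this is
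equivalent to $D_n\mid b_n$ for all $n$, where $D_n$ is the product of the primes
$p\le n$ in $\cP$. Theorem \ref{main} shows that the exact threshold is
$e^\delta$. For the primes in one reduced residue class modulo $q$ it is
$e^{1/\varphi(q)}$, where $\varphi$ is Euler's function.

\bigskip

{\bf Example 4.2: Congruences of Higher Order}.
Polynomials with integer coefficients satisfy (\ref{higher}) for all $p$ and $k$.
Conditions of this kind were studied by Pila and Rodriguez Villegas \cite{Pi:Ro}.
Fix $k$ and assume (\ref{higher}) for every prime. By Lemma \ref{transl} this is
equivalent to $D_n\mid b_n$ for all $n$, where
\[
D_n:=\prod_{i=1}^k\ \prod_{p\le n/i}p .
\]
By Theorem \ref{main}, $a_n$ is a polynomial as soon as
\[
\limsup_{n\to\infty}|a_n|^{1/n}<\exp\Bigl(1+\frac12+\dots+\frac1k\Bigr),
\]
and the constant is best possible.

\bigskip

{\bf Example 4.3: Factorial Moments}.
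Take $b_n=n!$, so that $a_n=\lfloor e\,n!\rfloor$ for $n\ge1$. This is a
pseudo-polynomial, and its moments satisfy $b_{n+1}=(n+1)b_n$. Every prime $p$
divides $b_n$ for $n\ge p$, yet no $b_n$ is zero. Here $P_0$ and $P_1$ have
different degrees and $v(\det T_1)=1$, so the inclusion
$(\sigma\Lambda)T_1\subseteq\Lambda$ in the proof of Lemma \ref{back} is strict.
Thus the growth hypothesis in Corollary \ref{holo} cannot be omitted.

\end{document}
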